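\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{esint}
\usepackage{fullpage}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\minn}{m_{in}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\arsinh}{\operatorname{arsinh}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{Fill-ins and the Bray inner mass of nearly round spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which Bartnik data near those of the Euclidean unit sphere bound a compact $3$-manifold of nonnegative scalar curvature. To first order the answer is a cone: the quasilocal energy must be nonnegative and the quasilocal center of mass must lie in the unit ball. Inside the cone we compute Bray's inner mass to first order, and we deduce its limits on small and on large spheres. At the vertex of the cone we obtain an exact result: every nearly Euclidean static vacuum ball is the only fill-in of its own boundary data, among manifolds of arbitrary geometry and topology. This proves Jauregui's conjecture on static vacuum fill-ins for nearly round data with antipodal symmetry.
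\end{abstract}

\maketitle

\section{Introduction}

Bartnik's quasilocal mass \cite{Bar} measures a surface by the least ADM mass of its extensions. Bray's inner mass \cite{Bray} measures it instead by the largest black hole that can be placed inside it. For Bray's outer version $m_{out}$ of Bartnik's mass, the large-sphere limit follows from \cite{HI}, and Wiygul \cite{W} found the small-sphere limit by computing $m_{out}$ to first order near the round sphere. To our knowledge neither limit has been found for the inner mass. Before estimating it, one has to decide whether the surface has any admissible interior at all. This is the fill-in problem of Bartnik and Gromov (see \cite{Gro,Jau,SWW}). Here we solve it to first order for all nearly round data, and exactly for nearly round data with antipodal symmetry.

Let $B$ be the closed unit ball in $(\R^3,\delta)$, and let $\gamma_0$ be the round metric on $S^2=\partial B$. \emph{Bartnik data} consist of a smooth metric $\gamma$ and a smooth positive function $H$ on $S^2$. Mean curvature is the divergence of the outward unit normal $\nu$, so that $B$ has data $(\gamma_0,2)$; this sign is opposite to that of \cite{W}.

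A \emph{fill-in} of $(\gamma,H)$ is a smooth, compact, connected, orientable Riemannian $3$-manifold $(\Omega,g)$ with scalar curvature $R\ge0$ whose boundary consists of
\begin{itemize}
\item a copy of $S^2$ with induced metric $\gamma$ and mean curvature $H_g\ge H$, and
\item a possibly empty minimal surface, called the \emph{horizon}.
\end{itemize}
Let $A(\Omega)$ be the infimum of the areas of the surfaces separating the horizon from $S^2$, with $A(\Omega)=0$ if there is no horizon. The \emph{inner mass} is
\begin{equation}
\minn[\gamma,H]:=\sup\left\{\sqrt{A(\Omega)/16\pi}\;:\;\Omega\mbox{ is a fill-in of }(\gamma,H)\right\}.
\end{equation}
We measure the deviation of the data from the unit sphere by
\begin{equation}
\epsilon:=\norm{\gamma-\gamma_0}_{C^6}+\norm{H-2}_{C^5},
\end{equation}
and we define the \emph{energy} and the \emph{dipole moment}
\begin{equation}
E:=\frac1{16\pi}\int_{S^2}(6-2H-\tr\gamma),\qquad D:=\frac1{8\pi}\int_{S^2}(2-H)\,x\in\R^3,
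\end{equation}
with trace and measure given by $\gamma_0$. By \cite{W} we have $m_{out}=E+O(\epsilon^2)$. The point $D/E$ plays the role of a center of mass.

\begin{theorem}\label{cone}
For every $\theta\in(0,1)$ there are $\epsilon_0,K>0$ such that the following hold whenever $\epsilon<\epsilon_0$.
\begin{enumerate}
\item[(i)] If $\abs{D}>(1+\theta)E+K\epsilon^2$, then $(\gamma,H)$ has no fill-in.
\item[(ii)] If $\abs{D}<(1-\theta)E-K\epsilon^2$, then $(\gamma,H)$ has a fill-in with a horizon, and
\[
\abs{\minn[\gamma,H]-E}\le K\epsilon^2 .
\]
\end{enumerate}
\end{theorem}

The basic known obstruction to fill-ins is the nonnegativity of the Brown--York mass, due to Shi and Tam \cite{ST}, which near the round sphere reads $E\ge-O(\epsilon^2)$. Theorem \ref{cone} shows that there is exactly one more obstruction at first order. For example, the data $\gamma=\gamma_0$, $H=2-t(1+4x_3)$ have $E=t/2$ and $\abs D=2t/3$. For small $t>0$ they have positive Brown--York and Hawking masses, but no fill-in. For earlier existence and nonexistence results see \cite{Jau,JMT,SWW}, and see \cite{EKM} for the spacetime setting.

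For a sphere $\Sigma$ in a Riemannian $3$-manifold we write $\minn[\Sigma]$ for the inner mass of its induced data.

\begin{cor}\label{limits}
(i) Let $p$ be a point in a smooth Riemannian $3$-manifold with $R\ge0$, and let $B_\tau$ be the geodesic ball with center $p$ and radius $\tau$. Then
\[
\minn[\partial B_\tau]=\frac{R(p)}{12}\tau^3+O(\tau^5).
\]
(ii) Let $g$ be a smooth metric on the complement of a ball in $\R^3$, with $\abs{\partial^j(g-\delta)}=O(\abs x^{-\alpha-j})$ for $j\le6$ and some $\alpha>1/2$. Suppose that $g$ has integrable scalar curvature and ADM mass $m>0$. Then $\minn[\{\abs x=r\}]\to m$ as $r\to\infty$.
\end{cor}

Jauregui \cite{Jau} studied the threshold
\begin{equation}
\lambda_0:=\sup\{\lambda>0:(\gamma,\lambda H)\mbox{ has a fill-in}\},
\end{equation}
which is positive and finite when $\gamma$ has positive curvature. He conjectured that $(\gamma,\lambda_0H)$ has a static vacuum fill-in; see also \cite{And,AndS}. This is the interior counterpart of Bartnik's conjecture on mass minimizers. Here $(\bar g,V)$ is \emph{static vacuum} if $V>0$, $\nabla^2V=V\Ric$ and $\Delta V=0$. Our second theorem shows that nearly Euclidean static vacuum balls lie exactly at the threshold.

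\begin{theorem}\label{rigid}
There is $\varepsilon_0>0$ with the following property. If $(\bar g,V)$ is a smooth static vacuum solution on $B$ with $\norm{\bar g-\delta}_{C^2}+\norm{V-1}_{C^2}<\varepsilon_0$, then every fill-in of the Bartnik data of $\bar g$ is isometric to $(B,\bar g)$.
\end{theorem}

\begin{cor}\label{thr}
As $\epsilon\to0$ we have $\lambda_0=1+E-\abs D+o(\epsilon)$. If $\epsilon$ is small and $(\gamma,H)$ is invariant under the antipodal map, then $(\gamma,\lambda_0H)$ has exactly one fill-in. It is static vacuum, and its Bartnik data are exactly $(\gamma,\lambda_0H)$.
\end{cor}

By scaling, Theorem \ref{rigid} applies to all sufficiently small geodesic balls around any point of any static vacuum $3$-manifold. Such balls therefore have inner mass zero. The static condition is the natural one, since by Corvino's theorem \cite{Cor} the scalar curvature of a domain without a static potential can be increased by a compactly supported deformation.

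Rigidity among all fill-ins was known for Euclidean domains \cite{Miao,ST}, and there is a version with horizon for Schwarzschild domains \cite{LM}. For a positive cosmological constant, Zhang and Zhao \cite{ZZ} recently proved it for small spherical caps. For small balls in a general static space, Qing and Yuan \cite{QY}, following \cite{BM}, proved rigidity among metrics $C^2$-close to the given one. See \cite{AH} for the second variation in the exterior problem. Theorem \ref{rigid} assumes no symmetry of $\bar g$ and no closeness of the competitor.

Two questions remain open. Theorem \ref{cone} leaves undecided a thin layer around the cone $\abs D=E$, and we do not know whether $\lambda_0$ is attained for nearly round data without symmetry.

The constructions behind Theorem \ref{cone}(ii) and Corollary \ref{thr} adapt the linear analysis of \cite{W} to the ball. The main work lies in Theorems \ref{cone}(i) and \ref{rigid}, where nothing is known about the geometry of the fill-in. We use Stern's level set method \cite{Stern} in the form developed by Bray, Kazaras, Khuri and Stern \cite{BKKS}; the boundary term it produces also appears in \cite{AKY}. From Dong and Song \cite{DS} we take the idea of working on the set where three harmonic functions have nearly orthonormal gradients.

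For Theorem \ref{cone}(i) we weight Stern's inequality by an affine function that is positive on $B$. The weight is negative on a half-space, and we show that the energy which a linearized gravitational field carries there is always compensated. For Theorem \ref{rigid} we add to Stern's inequality a small, truncated, weighted Einstein--Hilbert action, chosen so that the static equations cancel all linear terms.

Section 2 contains the constructions and Section 3 the estimates for arbitrary fill-ins. The theorems and corollaries are deduced in Section 4. Two appendices contain the supporting computations.

\section{Construction of fill-ins}

For a variation $k$ of a metric on $B$, write $\dot R[k]$, $\dot{\Ric}[k]$ and $\dot H[k]$ for the linearized scalar, Ricci and mean curvatures, and $k^\top$ for the restriction of $k$ to $TS^2$. At a static vacuum solution whose boundary has second fundamental form $A$, integration by parts gives the standard identity
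\begin{equation}\label{green}
\int_BV\dot R[k]=-\int_{S^2}\left(2V\dot H[k]+\langle VA-(\partial_\nu V)\gamma,k^\top\rangle\right).
\end{equation}
At $\delta$ it holds for every affine function $V$ and becomes
\begin{equation}\label{flat}
\int_BV\dot R[k]=-\int_{S^2}\left(2V\dot H[k]+V(0)\tr k^\top\right).
\end{equation}
If $k^\top=\gamma-\gamma_0$ and $\dot H[k]=H-2$, the right-hand side equals $16\pi(V(0)E+\nabla V\cdot D)$. For the rest of this section all linearizations are taken at $\delta$.

\begin{lemma}\label{lin}
Let $f$ be a constant, $\omega$ a smooth symmetric $2$-tensor on $S^2$, and $\eta$ a smooth function on $S^2$. There are a smooth tensor $k=v\delta+L_\xi\delta$ on $B$ and an affine function $\eta_0$ such that
\[
\dot R[k]=-2\Delta v=f,\qquad k^\top=\omega,\qquad\dot H[k]=\eta+\eta_0,
\]
and $\norm k_{C^3}\le C(\abs f+\norm\omega_{C^6}+\norm\eta_{C^5})$. If $f$, $\omega$ and $\eta$, substituted for $\dot R[k]$, $k^\top$ and $\dot H[k]$, satisfy \eqref{flat} for all affine $V$, then $\eta_0=0$.
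\end{lemma}

\begin{proof}
Subtracting $-\frac f{12}\abs x^2\delta$, we may assume $f=0$. As in \cite{W}, write $\omega=\varpi\gamma_0+L_W\gamma_0$, and seek a harmonic $v$ and a field $\xi$ equal to $W+\xi^\perp\nu$ on $S^2$. The boundary conditions become
\[
v+2\xi^\perp=\varpi,\qquad\partial_rv-v-(\Delta_{\gamma_0}+2)\xi^\perp=\eta+\eta_0 .
\]
Eliminating $\xi^\perp$, we find on spherical harmonics of degree $\ell$ that
\begin{equation}\label{modes}
-\ell(\ell-1)v_\ell=2(\eta+\eta_0)_\ell-(\ell-1)(\ell+2)\varpi_\ell .
\end{equation}
This determines $v_\ell$ for $\ell\ge2$. For $\ell\le1$ it determines $\eta_0$, and we take $v_\ell=0$. The boundary values of $v$ and $\xi$ are then controlled in the Sobolev space $W^{6,2}(S^2)\subset C^{4,1/2}(S^2)$. Extending $\xi$ radially with a cutoff gives the estimate. The last assertion follows by applying \eqref{flat} with $V=\eta_0$.
\end{proof}

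We first place a black hole at the center of mass.

\begin{prop}\label{hole}
For every $\theta\in(0,1)$ there are $\epsilon_0,K>0$ such that data with $\epsilon<\epsilon_0$ and $\abs D<(1-\theta)E-K\epsilon^2$ have a fill-in $\Omega$ with a horizon and with $\sqrt{A(\Omega)/16\pi}\ge E-K\epsilon^2$.
\end{prop}

\begin{proof}
Implicit constants depend only on $\theta$. Let $K_1$ be a large constant, and assume $K\ge K_1$ and $K_1\epsilon\le1$. Set $\mu=E-\frac7{12}K_1\epsilon^2$ and $x_0=D/\mu$. Then $0<\mu=O(\epsilon)$ and $\abs{x_0}<1-\theta$. The Poisson kernel $\Pi=(1-\abs{x_0}^2)\abs{x-x_0}^{-3}$ satisfies $\int_{S^2}V\Pi=4\pi V(x_0)$ for affine $V$. Hence the data
\[
f=K_1\epsilon^2,\qquad\omega=\gamma-\gamma_0,\qquad\eta=H-2+2\mu\Pi+K_1\epsilon^2
\]
satisfy \eqref{flat}. Lemma \ref{lin} gives a metric $g'=\delta+k$ with $\norm k_{C^3}=O(\epsilon)$ that induces $\gamma$ and has
\[
R_{g'}=K_1\epsilon^2+O(\epsilon^2),\qquad H_{g'}=H+2\mu\Pi+K_1\epsilon^2+O(\epsilon^2).
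\]

Let $G$ and $G_0$ be the Dirichlet Green's functions of $-\Delta_{g'}$ and $-\Delta_\delta$ with source $4\pi\delta_{x_0}$. Freezing the coefficients of $g'$ at $x_0$ gives
\[
\abs{G-G_0}+\abs{x-x_0}\abs{\partial(G-G_0)}\le C\epsilon\abs{x-x_0}^{-1},
\]
and $\partial_rG_0=-\Pi$ on $S^2$. So $g=(1+\mu G/2)^4g'$ induces $\gamma$ and has mean curvature $H+K_1\epsilon^2+O(\epsilon^2)$. If $K_1$ is large, then $R_g\ge0$ and $H_g\ge H$. Moreover
\[
g\ge(1-C\epsilon)\left(1+\frac\mu{2\abs{x-x_0}}\right)^4\delta ,
\]
so every surface enclosing $x_0$ has area at least $(1-C\epsilon)16\pi\mu^2$. Small spheres around $x_0$ have negative mean curvature, while $S^2$ has positive mean curvature. Thus there is a minimal surface enclosing $x_0$, and the region outside it is the required fill-in.
\end{proof}

Next we construct static fill-ins. The interior static problem was studied in \cite{And}, and for the exterior problem a symmetry assumption was used in \cite{MiaoS}.

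\begin{prop}\label{static}
If $(\gamma,H)$ is antipodally invariant and $\epsilon$ is small, then there are $\lambda>0$ and a smooth static vacuum solution $(\bar g,V)$ on $B$ with Bartnik data $(\gamma,\lambda H)$. As $\epsilon\to0$, $(\bar g,V)$ tends to $(\delta,1)$ in $C^{3,1/2}$.
\end{prop}

\begin{proof}
The static vacuum equations say that $\mathbf g=V^2dt^2+g$ is Ricci flat. Put $X=-\dv_\delta g+\frac12d\tr_\delta g+V\,dV$, and consider
\begin{equation}\label{gauged}
\Ric[\mathbf g]+\tfrac12L_X\mathbf g=0\ \mbox{ in }B,\qquad X=0,\quad g^\top=\gamma,\quad H_g=\lambda H\ \mbox{ on }S^2 .
\end{equation}
Anderson and Khuri \cite[Section 3]{AK} showed that for fixed $\lambda$ this is an elliptic boundary value problem. Up to a sign, its linearization at $(\delta,1)$ is
\[
(k,v)\mapsto\left(\dot{\Ric}[k]-\nabla^2v+\tfrac12L_{\dot X}\delta,\ \Delta v,\ \dot X|_{S^2},\ k^\top,\ \dot H[k]\right),
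\]
where $\dot X=-\dv k+\frac12d\tr k+dv$. We also treat $\lambda$ as an unknown, restrict to antipodally invariant objects, and normalize by $\int_{S^2}(V-1)=0$. We claim that the linearization is then an isomorphism.

For surjectivity it suffices, by ellipticity, to treat smooth data. Let $S$ be their first component. Solve for $v$. Next solve a Dirichlet problem for a field $Y$, with the boundary values prescribed for $\dot X$, such that $S'=S+\nabla^2v-\frac12L_Y\delta$ satisfies $\dv S'=\frac12d\tr S'$. On the ball this condition allows us to solve $\dot{\Ric}[k]=S'$ \cite{Gur}. For harmonic $v'$ we have $\dot{\Ric}[v'\delta+L_\xi\delta]=-\frac12\nabla^2v'$. So by Lemma \ref{lin} we can add a pair $(v'\delta+L_\xi\delta,-v'/2)$ to obtain the prescribed $k^\top$, and the prescribed $\dot H[k]$ up to an affine function. Adding $L_\xi\delta$ with $\xi=0$ on $S^2$ changes $\dot X$ by $-\Delta\xi$ and leaves the Bartnik data alone, so we can arrange $\dot X=Y$. After averaging under the antipodal map the affine function is constant, and it is absorbed by varying $\lambda$. Adding a constant to $v$ gives the normalization.

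For an element of the kernel, the Bianchi identity makes $\dot X$ harmonic, so $\dot X=0$. Then $\dot R[k]=0$, and \eqref{flat} shows that the variation of $\lambda$ vanishes. Since $\dot{\Ric}[k+2v\delta]=0$, we have $k=-2v\delta+L_\xi\delta$ for some $\xi$. The condition $k^\top=0$ makes the tangential part of $\xi$ a conformal Killing field, whose divergence has degree $1$. By \eqref{modes} $v$ is affine, and symmetry and the normalization give $v=0$. Now $\xi$ restricts to an infinitesimal isometry of the sphere, hence to a rigid motion, and $\Delta\xi=0$. So $k=0$.

The implicit function theorem gives a solution of \eqref{gauged}, which is smooth by elliptic regularity. By the Bianchi identity $X$ solves $\nabla^*\nabla X=\Ric(X)$ with respect to $\mathbf g$. It vanishes on the boundary and the curvature is small, so $X=0$.
\end{proof}

\section{Harmonic maps on an arbitrary fill-in}

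Call a compact Riemannian $3$-manifold $N$ \emph{simple} if it is diffeomorphic to a ball with finitely many disjoint open balls removed from its interior, and its inner boundary is minimal. We use the following result of Huisken and Ilmanen \cite[Lemma 4.1]{HI}. In an asymptotically flat $3$-manifold with compact minimal boundary, the metric completion of the region outside all compact minimal surfaces is diffeomorphic to $\R^3$ minus finitely many balls and has minimal boundary. It is called the exterior region.

Any fill-in $\Omega$ can be extended across $S^2$ by an end that is Euclidean near infinity and foliated by strictly mean convex spheres. The exterior region contains this end by the maximum principle. Its part inside $S^2$ is a simple fill-in $N$ of the same data, and $N=\Omega$ if $N$ has no inner boundary.

Let $N$ be simple, with outer boundary $\Sigma$. Let $U=(u_1,u_2,u_3):N\to\R^3$ be harmonic, with Neumann conditions on the inner boundary, and suppose that $U$ maps $\Sigma$ diffeomorphically onto a sphere centered at the origin. For a unit vector $a$ put $u_a=a\cdot U$.

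\begin{lemma}\label{stern}
For $u=u_a$ and every Lipschitz function $\phi\ge0$,
\begin{multline*}
\int_N\frac{\phi(u)}2\left(\frac{\abs{\nabla^2u}^2}{\abs{\nabla u}}+R\abs{\nabla u}\right)+\int_N\phi'(u)\langle\nabla u,\nabla\abs{\nabla u}\rangle\\
\le\int_\Sigma\phi(u)\,\partial_\nu\abs{\nabla u}+\int_{\min u}^{\max u}\phi(t)\left(2\pi-\int_{\Sigma\cap\{u=t\}}\kappa\right)dt,
\end{multline*}
where $\kappa$ is the geodesic curvature of the boundary of $\{u=t\}$. Equality holds if the level sets with $t\in\operatorname{supp}\phi$ contain no critical points and those with $t\in(\min u,\max u)\cap\operatorname{supp}\phi$ are discs.
\end{lemma}

\begin{proof}
By the Hopf lemma $\nabla u\ne0$ on $\Sigma$. Since $N$ is simply connected, a component of a regular level set that missed $\Sigma$ would cut off a region on which $u$ is constant. So each regular level set is connected and has boundary, and its Euler characteristic is at most $1$.

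For $\phi=1$ the inequality is now \cite[Proposition 4.2]{BKKS}. The proof there integrates the identity \eqref{bochner} and applies the coarea formula and then Gauss--Bonnet on each level set separately. The inner boundary contributes nothing, by \eqref{bdy} with $p=0$ and $H_g=0$. Critical points are handled by Sard's theorem, after replacing $\abs{\nabla u}$ by $(\abs{\nabla u}^2+\varepsilon)^{1/2}$. Each step is unaffected if we first multiply by $\phi(u)\ge0$, except that the integration by parts produces the term containing $\phi'$. Under the last hypothesis each step is an equality.
\end{proof}

Let $\Gamma$ be the matrix with entries $\langle du_i,du_j\rangle$, and let $\Ocal=\{\abs{\Gamma-I}<3/4\}$, using the Hilbert--Schmidt norm. This set misses the inner boundary, where $\Gamma$ is singular. On $\Ocal$ the map $U$ is a local diffeomorphism, and we use $y=U$ as local coordinates, with derivatives $\partial$ and measure $dy$. We do not need $U$ to be injective: the divergence theorem in these coordinates holds for any vector field supported in $\Ocal$. The inverse metric is $\Gamma$, and the Hessians $\nabla^2u_i$ are the negatives of the Christoffel symbols. Hence on $\Ocal$
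\begin{equation}\label{compare}
C^{-1}\abs{\partial\Gamma}^2\le\sum_i\frac{\abs{\nabla^2u_i}^2}{\abs{\nabla u_i}}\le C\abs{\partial\Gamma}^2 .
\end{equation}
Fix a smooth cutoff $\chi$, a function of $\abs{\Gamma-I}$ with values in $[0,1]$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Let $T=\{1/4\le\abs{\Gamma-I}\le1/2\}$, so that $\abs{\partial\chi}\le C\abs{\partial\Gamma}1_T$.

\subsection*{The center of mass}

\begin{prop}\label{obstruct}
For every $\theta\in(0,1)$ there are $\epsilon_0,K>0$ such that data with $\epsilon<\epsilon_0$ that have a fill-in satisfy $\abs D\le(1+\theta)E+K\epsilon^2$.
\end{prop}

\begin{proof}
Constants may depend on $\theta$. We may assume that $\epsilon>0$ and, after a rotation, that $D=-\abs De_3$. Put
\[
r_1=1+\theta/4,\qquad r_2=1+\theta/3,\qquad z_0=1+\theta/2,\qquad \mathcal A=\{1\le\abs x\le2\}.
\]

\textbf{Step 1: gluing.} Choose a metric $\delta+k=dr^2+\gamma_r$ on a neighborhood of $\{\abs x\ge1\}$, with $k=0$ for $\abs x\ge r_1$ and $\norm k_{C^2}\le C\epsilon$, such that $S^2$ has metric $\gamma$ and mean curvature $H-\epsilon^2$, and $R>0$ along $S^2$. This only prescribes the $2$-jet of $\gamma_r$ at $r=1$. Extend $k$ smoothly to $B$. The integral of $V\dot R[k]$ over $\R^3$ vanishes for affine $V$, so \eqref{flat} gives
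\begin{equation}\label{source}
\int_{\mathcal A}VR\,dx=-16\pi(V(0)E+\nabla V\cdot D)+O(\epsilon^2).
\end{equation}

Let $(\Omega,g)$ be a fill-in. Replace $g$ by $\varphi^4g$, where $-\Delta\varphi$ is a tiny positive constant, $\varphi=1$ on $S^2$, and $\partial_\nu\varphi=0$ on the horizon. Then $R>0$ on $\Omega$ and $H_g>H-\epsilon^2$.

By \cite[Theorem 5]{BMN}, if two metrics agree along a boundary and the first has strictly larger mean curvature, then the first can be changed in an arbitrarily thin collar so as to equal the second near the boundary, with scalar curvature arbitrarily little below the minimum of the two. We thus obtain a smooth metric on $\Omega\cup\{\abs x\ge1\}$ that has $R\ge0$ on $\Omega$ and equals $\delta+k$ outside. Let $M$ be its exterior region. It contains $\{\abs x\ge1\}$, which is foliated by mean convex spheres. Write $M_0=M\setminus\{\abs x>1\}$.

\textbf{Step 2: two integral inequalities.} Let $U:M\to\R^3$ be harmonic, with Neumann conditions on $\partial M$, and with $\xi:=U-x\to0$ at infinity. For $\abs x\ge r_1$ the map $\xi$ is Euclidean harmonic and has zero flux, so $\xi=O(\abs x^{-2})$. In the coordinates $y=U$ the metric is therefore $\delta+O(\abs y^{-3})$, with corresponding decay of derivatives.

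Apply Lemma \ref{stern} to $\{\abs U\le L\}$. On its outer boundary $\partial_\nu\abs{\nabla u}=O(L^{-4})$ and $2\pi-\int\kappa=O(L^{-3})$. So for weights of at most linear growth the right-hand side tends to $0$ as $L\to\infty$. Taking $\phi=1$ and summing over the coordinate directions gives
\begin{equation}\label{energy}
\Ecal:=\sum_i\left(\int_M\frac{\abs{\nabla^2u_i}^2}{\abs{\nabla u_i}}+\int_{M_0}R\abs{\nabla u_i}\right)\le-\sum_i\int_{\mathcal A}R\abs{\nabla u_i}.
\end{equation}

Let $J=\norm\xi_{W^{2,1}(\mathcal A)}$. Since $\xi$ is harmonic and decays on $\{\abs x>r_1\}$, its second derivatives on $\{\abs x\ge3/2\}$ are at most $C\norm{\partial^2\xi}_{L^1(\mathcal A)}\abs x^{-4}$. Integration from infinity and the Poincar\'e inequality on $\mathcal A$ give $J\le C\norm{\partial^2\xi}_{L^1(\mathcal A)}$. We also have
\begin{equation}\label{xi}
\abs{\partial^j\xi}\le CJ\abs x^{-2-j}\quad\mbox{for }\abs x\ge r_2\mbox{ and }j\le3 .
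\end{equation}
By Cauchy--Schwarz, $J\le C\sqrt{\Ecal(1+J)}+C\epsilon(1+J)$, while \eqref{energy} gives $\Ecal\le C\epsilon(1+J)$. Hence $J$ is small, and then $J\le C(\sqrt\Ecal+\epsilon)$. Now \eqref{source} and \eqref{energy} give $\Ecal\le48\pi E+C\epsilon\sqrt\Ecal+C\epsilon^2$, so
\begin{equation}\label{apriori}
E\ge-C\epsilon^2,\qquad\Ecal+J^2\le C(\max(E,0)+\epsilon^2).
\end{equation}

By the maximum principle, $\abs U\le r_2+CJ<z_0$ inside the sphere $\{\abs x=r_2\}$. Outside it $U$ is $C^1$-close to the identity. So for $u=u_3$, Lemma \ref{stern} is an equality when $\phi(t)=(t+z_0)_-$. Subtract this equality from the inequality for $\phi(t)=(t+z_0)_+$. The terms containing $\phi'$ combine to
\[
\int_{\{\abs U\le L\}}\langle\nabla u,\nabla\abs{\nabla u}\rangle=\int_{\{\abs U=L\}}(\abs{\nabla u}-1)\partial_\nu u\to0 .
\]
Since $(u+z_0)R\ge0$ on $M_0$, equation \eqref{source} with $V=x_3+z_0$ yields
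\begin{equation}\label{moment}
\int_M(u+z_0)\frac{\abs{\nabla^2u}^2}{\abs{\nabla u}}\le16\pi(z_0E-\abs D)+C\epsilon(J+\epsilon).
\end{equation}

\textbf{Step 3: linearization.} Suppose the proposition fails. Then there is a sequence of data with fill-ins such that $\epsilon<1/n$ and $\abs D>(1+\theta)E+n\epsilon^2$; we suppress the index $n$. Put $\rho=E+\sqrt n\,\epsilon^2$. By \eqref{apriori}, for large $n$ we have
\[
\rho>0,\qquad\rho\to0,\qquad\epsilon^2=o(\rho),\qquad\Ecal+J^2\le C\rho .
\]
Also $z_0E-\abs D\le-\theta\rho/2$. So \eqref{moment} gives
\begin{equation}\label{negative}
\limsup_{n\to\infty}\frac1\rho\int_M(u+z_0)\frac{\abs{\nabla^2u}^2}{\abs{\nabla u}}\le-8\pi\theta .
\end{equation}

Let $h=\Gamma-I$. By \eqref{compare}, $\int_\Ocal\abs{\partial h}^2dy\le C\rho$. The divergence theorem for the field $\chi^2\abs h^2y/(1+\abs y^2)$ gives the Hardy inequality
\[
\int\frac{\chi^2\abs h^2}{1+\abs y^2}\,dy\le C\int\abs{\partial(\chi\abs h)}^2dy\le C\rho .
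\]
On $T$ we have $\abs h\ge1/4$, and $\abs y\le z_0$ by \eqref{xi}. It follows that
\begin{equation}\label{cutoff}
\int\abs{\partial\chi^2}(1+\abs{\partial h})\,dy\le C\rho .
\end{equation}
If $\psi\in C_c^\infty(\R^3)$, write $\psi$ as the divergence of the gradient of its Newtonian potential. The divergence theorem and \eqref{cutoff} then show that $\int\chi^2\psi(U)\,dy\to\int_{\R^3}\psi$.

By these bounds and Cauchy--Schwarz, after passing to a subsequence there is a symmetric matrix $\bar h$ on $\R^3$, with $\bar h\in L^2_{loc}$ and $\partial\bar h\in L^2$, such that for all test functions $\psi$
\[
\rho^{-1/2}\int\chi^2h\,\psi(U)\,dy\to\int\bar h\psi,\qquad\rho^{-1/2}\int\chi^2\partial h\,\psi(U)\,dy\to\int(\partial\bar h)\psi .
\]
The second limit is identified as the derivative of the first by integrating by parts and using \eqref{cutoff}.

On $\Ocal$, with summation over repeated indices, we have
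\begin{align*}
\partial_jh_{ij}-\tfrac12\partial_i\tr h&=O(\abs h\abs{\partial h}),\\
R&=\partial_i\big(\partial_i\tr h-\partial_jh_{ij}+O(\abs h\abs{\partial h})\big)+O(\abs{\partial h}^2),\\
(\nabla^2u)_{ij}&=\tfrac12(\partial_ih_{j3}+\partial_jh_{i3}-\partial_3h_{ij})+O(\abs h\abs{\partial h}).
\end{align*}
The first line is the harmonicity of the coordinates. Test these equations with $\rho^{-1/2}\chi^2\psi(U)$. The quadratic terms and the terms containing $\partial\chi^2$ tend to zero, and so does the term containing $R$, because $\int\chi^2\abs R\le C(\rho+\epsilon)=o(\sqrt\rho)$.

The first two equations give $\dv\bar h=\frac12\partial\tr\bar h$ and $\Delta\tr\bar h=0$. Since $\partial\bar h\in L^2$, it follows that $\partial\tr\bar h=0$ and $\dv\bar h=0$. By the third equation, $\rho^{-1/2}\nabla^2u$ converges in the same weak sense to
\[
\Theta_{ij}=\tfrac12(\partial_i\bar h_{j3}+\partial_j\bar h_{i3}-\partial_3\bar h_{ij}).
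\]
Thus $\tr\Theta=0$, $\partial_i\partial_j\Theta_{ij}=0$ and $\Theta_{i3}=\frac12\partial_i\bar h_{33}$. By \eqref{xi} we may assume that on $\{\abs x>r_2\}$ the convergence is locally uniform and dominated by $C\abs x^{-4}$, and that $\Theta$ is there the Hessian of a harmonic function.

Split $u+z_0$ into its positive and negative parts. By dominated convergence, the contribution of the negative part to the left-hand side of \eqref{negative} tends to $-\int(x_3+z_0)_-\abs\Theta^2$. For the positive part, multiply the integrand by $\chi^2$ and use
\[
\abs{\nabla^2u}^2\ge2\sqrt\rho\,\langle\nabla^2u,\Psi(U)\rangle-\rho\abs{\Psi(U)}^2,
\]
where $\Psi$ is a test tensor supported in $\{x_3>-z_0\}$. Passing to the limit and taking the supremum over $\Psi$ shows that the lower limit of this contribution is at least $\int(x_3+z_0)_+\abs\Theta^2$. Hence $\int(x_3+z_0)\abs\Theta^2<0$. After a translation this contradicts Lemma \ref{first} in Appendix B.
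\end{proof}

\subsection*{Comparison with a static ball}

\begin{prop}\label{simple}
Let $(\bar g,V)$ be a smooth static vacuum solution on $B$ with Bartnik data $(\gamma,H)$. If $\varepsilon:=\norm{\bar g-\delta}_{C^2}+\norm{V-1}_{C^2}$ is sufficiently small, then every simple fill-in $(N,g)$ of $(\gamma,H)$ is isometric to $(B,\bar g)$.
\end{prop}

\begin{proof}
The constants $c,C>0$ below are absolute, and bars denote quantities of $\bar g$. The $\bar g$-harmonic extension of the identity of $S^2$ is a diffeomorphism of $B$ that is $C\varepsilon$-close to the identity in $C^2$. So we may assume that the Cartesian coordinates $y$ on $B$ are $\bar g$-harmonic, and that $\bar\Gamma=\bar g^{-1}$ and $V$ are $C\varepsilon$-close to $I$ and $1$ in $C^1$.

We consider two situations.
\begin{enumerate}
\item[(a)] $(N,g)$ is the given fill-in, and $U$ is the harmonic map that equals the identity on $S^2$ and has Neumann conditions on the inner boundary. By the maximum principle $U(N)\subset B$.
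\item[(b)] $N=B$, $U$ is the identity, and $g$ is any metric near $\bar g$ that induces $\gamma$.
\end{enumerate}
In both cases put $P=\partial_\nu U$ on $S^2$. There $\Gamma=\gamma^{-1}+P\otimes P$, with $\gamma^{-1}$ regarded as a tensor on $\R^3$.

\textbf{Step 1: two integral formulas.} On $S^2$ let $s_a=\abs{\nabla^\gamma(a\cdot y)}$. Averaging over unit vectors $a$, define
\begin{gather*}
w=\fint\abs{\nabla u_a},\qquad q=\fint\frac{\abs{\nabla^2u_a}^2-(\Delta u_a)^2}{2\abs{\nabla u_a}},\\
\beta(P)=-\fint\left(\Delta_\gamma(a\cdot y)\arsinh\frac{a\cdot P}{s_a}+H\sqrt{s_a^2+(a\cdot P)^2}\right).
\end{gather*}
Then
\begin{equation}\label{S}
\int_Nq\,dv+\frac12\int_NwR\,dv+\int_{S^2}w(H_g-H)\le4\pi+\int_{S^2}\beta(P).
\end{equation}
In case (a) this follows from Lemma \ref{stern} with $\phi=1$ and from \eqref{bdyint}. In case (b) the level sets are discs without critical points, so \eqref{bochner} and \eqref{bdyint} give \eqref{S} with equality.

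Next, by Appendix A there are functions $L$ and $L^i$ of $(y,\Gamma,\partial\Gamma)$ such that
\begin{equation}\label{EH}
\frac12\int_N\zeta R\,dv+\int_{S^2}\zeta H_g=\int\left(\zeta L+L^i\partial_i\zeta\right)dy
\end{equation}
for every $\zeta$ with compact support in $\Ocal$, not necessarily vanishing on $S^2$. The functions $L$ and $L^i$ are smooth, and they are polynomials in $\partial\Gamma$ of degrees at most $2$ and $1$ respectively.

After multiplying $V$ by a constant $1+C\varepsilon$, the function $\sigma:=V-\bar w$ on $B$ satisfies $\sigma\ge0$ and $\norm\sigma_{C^1}\le C\varepsilon$. Define
\[
\Lambda(y,\Gamma,\partial\Gamma)=q\,(\det\Gamma)^{-1/2}-\sigma L-L^i\partial_i\sigma .
\]

\textbf{Step 2: the linear terms.} In case (b), add \eqref{S} to \eqref{EH} with $\zeta=\sigma$:
\begin{equation}\label{sum}
\frac12\int_B(w+\sigma)R\,dv+\int_{S^2}(w+\sigma)(H_g-H)=4\pi+\int_{S^2}(\beta(P)-\sigma H)-\int_B\Lambda\,dy .
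\end{equation}
The left-hand side vanishes at $\bar g$, so
\begin{equation}\label{zero}
4\pi+\int_{S^2}(\beta(\bar P)-\sigma H)=\int_B\bar\Lambda\,dy .
\end{equation}
Since $\bar w+\sigma=V$, identity \eqref{green} shows that the first variation of the left-hand side of \eqref{sum} at $\bar g$ vanishes too.

Write the linearization of $\Lambda$ at $\bar\Gamma$ as $\Lambda_1(k)=\mathsf a\cdot k+\mathsf b^i\cdot\partial_ik$. The functions $\bar\Lambda$, $\mathsf a$ and $\mathsf b^i$ are $O(\varepsilon)$. Compactly supported variations give $\mathsf a=\partial_i\mathsf b^i$, so
\begin{equation}\label{div}
\Lambda_1(k)=\partial_i(\mathsf b^i\cdot k)\quad\mbox{for every }k .
\end{equation}
We may also vary $P$ arbitrarily on $S^2$. With $\beta_1=\partial_P\beta(\bar P)$ this gives, for every vector $Q$, the pointwise identity
\begin{equation}\label{bdylin}
y_i\mathsf b^i\cdot(Q\otimes\bar P+\bar P\otimes Q)\,dA_{\gamma_0}=\beta_1\cdot Q\,dA_\gamma .
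\end{equation}

\textbf{Step 3: the energy.} From now on we are in case (a). Functions on $B$ are pulled back by $U$. Put $h=\Gamma-\bar\Gamma$ and $Q=P-\bar P$, and define
\[
\Ecal=\int\chi^2\abs{\partial h}^2dy+\int_N(1-\chi^2)q\,dv+\int_{S^2}\min(1,\abs Q^2).
\]
All three terms are nonnegative, and they are finite by \eqref{S}. Where $\chi<1$ we have $\abs h\ge1/8$. On $S^2$ we have
\[
h=Q\otimes\bar P+\bar P\otimes Q+Q\otimes Q .
\]
So on $S^2$, $\abs Q\le C$ where $\chi>0$, and $\abs Q\ge c$ where $\chi<1$. Therefore
\begin{equation}\label{e1}
\int_{S^2}\left(1-\chi^2+\chi^2\abs Q^2+\chi^2\abs h^2\right)\le C\Ecal .
\end{equation}

On $T$ we have both $\abs{\partial\Gamma}^2\le Cq$ and $\abs{\partial\Gamma}^2\le2\abs{\partial h}^2+C\varepsilon^2\abs h^2$. Hence
\[
\int_T\abs{\partial\Gamma}^2dy\le C\Ecal+C\varepsilon^2\int\chi^2\abs h^2dy .
\]
The divergence theorem for the field $\chi^2\abs h^2y$, together with $\abs y\le1$, gives
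\[
\int\chi^2\abs h^2dy\le C\int\abs{\partial(\chi\abs h)}^2dy+C\int_{S^2}\chi^2\abs h^2\le C\Ecal+C\int_T\abs{\partial\Gamma}^2dy .
\]
For small $\varepsilon$ these two inequalities bound both of their left-hand sides by $C\Ecal$. Since $\abs{\partial\chi^2}\le C\chi\abs h\abs{\partial\Gamma}1_T$, we conclude that
\begin{equation}\label{e2}
\int\chi^2\abs h^2dy+\int\abs{\partial\chi^2}(1+\abs{\partial\Gamma})\,dy\le C\Ecal .
\end{equation}

\textbf{Step 4: the interior terms.} The coordinates $y$ are harmonic for both $g$ and $\bar g$. So the term $(\Delta u_a)^2$ in $q$ contributes nothing to $\Lambda$, $\bar\Lambda$ or $\Lambda_1$. The remaining part of $q(\det\Gamma)^{-1/2}$ is a positive definite quadratic form in $\partial\Gamma$ with coefficients smooth in $\Gamma$. Since $\partial\bar\Gamma$, $\sigma$ and $\partial\sigma$ are $O(\varepsilon)$, Taylor's theorem gives, on the support of $\chi$,
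\[
\Lambda\ge\bar\Lambda+\Lambda_1(h)+c\abs{\partial h}^2-C\varepsilon(\abs h^2+\abs{\partial h}^2).
\]
Write $\bar\Lambda=\dv Z$ with $Z(y)=y\int_0^1t^2\bar\Lambda(ty)\,dt=O(\varepsilon)$. Integrate against $\chi^2$, and apply the divergence theorem to the first two terms, using \eqref{div} and \eqref{bdylin}. By \eqref{e1} and \eqref{e2},
\begin{equation}\label{interior}
\int\chi^2\Lambda\,dy\ge\int_B\bar\Lambda\,dy+\int_{S^2}\chi^2\beta_1\cdot Q+c\int\chi^2\abs{\partial h}^2dy-C\varepsilon\Ecal .
\end{equation}

\textbf{Step 5: the boundary terms.} The derivative of the integrand of $\beta$ with respect to $p=a\cdot P$ is
\[
-\frac{H(p-a\cdot P_*)}{\sqrt{s_a^2+p^2}},\qquad\mbox{where }P_*=-\frac{\Delta_\gamma y}H=y+O(\varepsilon).
\]
It follows that $\beta(P)\le\beta(P_*)-c\min(1,\abs{P-P_*}^2)$ for all $P$. Near $P=y$ we have $s_a^2+p^2\approx1$, so $\beta$ is smooth and uniformly concave on a fixed neighborhood of $y$. Since $\bar P=y+O(\varepsilon)$, we have $\beta_1=O(\varepsilon)$. Using concavity for small $\abs Q$ and the global bound otherwise, we obtain
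\begin{equation}\label{boundary}
\beta(P)\le\beta(\bar P)+\chi^2\beta_1\cdot Q-c\min(1,\abs Q^2).
\end{equation}

\textbf{Step 6: conclusion.} Add \eqref{S} to \eqref{EH} with $\zeta=\chi^2\sigma\ge0$. Because $R\ge0$ and $H_g\ge H$,
\begin{align*}
0&\le\frac12\int_N(w+\zeta)R\,dv+\int_{S^2}(w+\zeta)(H_g-H)\\
&\le4\pi+\int_{S^2}\left(\beta(P)-\chi^2\sigma H\right)-\int_N(1-\chi^2)q\,dv-\int\chi^2\Lambda\,dy+\int\sigma L^i\partial_i\chi^2\,dy .
\end{align*}
Insert \eqref{interior} and \eqref{boundary}. The terms containing $\beta_1$ cancel, and the terms of order zero cancel by \eqref{zero}. By \eqref{e1} and \eqref{e2}, what remains is at most $-(c-C\varepsilon)\Ecal$. So $\Ecal=0$ if $\varepsilon$ is small.

Then $Q=0$, and $\chi h=0$ by \eqref{e2}. The closed set $\{h=0\}$ contains $S^2$. It is open because $\chi=1$ on a neighborhood of it. Hence $h=0$ on all of $N$. So there is no inner boundary, and $U$ is a local isometry to $(B,\bar g)$ that restricts to the identity on the boundary. It is therefore an isometry.
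\end{proof}

\section{Proofs of the theorems and their corollaries}

\subsection*{Proof of Theorem \ref{cone}}
Part (i) is Proposition \ref{obstruct}. The existence and the lower bound in (ii) are Proposition \ref{hole}. It remains to show that all nearly round data with a fill-in satisfy
\begin{equation}\label{upper}
\minn[\gamma,H]\le E+C\epsilon^2 .
\end{equation}
This is an instance of Bray's inequality $\minn\le m_{out}$. By \cite{W}, the data have a scalar-flat asymptotically flat extension of mass $E+O(\epsilon^2)$ whose boundary is outer-minimizing. Attach it to a fill-in $\Omega$. Because $S^2$ is outer-minimizing, every surface enclosing the horizon in the union has area at least $A(\Omega)$. Miao's smoothing \cite{Miao} gives metrics with $R\ge0$ that converge uniformly to the glued metric, with convergent masses. Bray's Penrose inequality \cite{Bray} bounds each of these masses below by $\sqrt{A/16\pi}$, where $A$ is the least area needed to enclose the horizon. In the limit we obtain \eqref{upper}.

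\subsection*{Proof of Theorem \ref{rigid}}
Given a fill-in $\Omega$, let $N$ be the simple fill-in obtained from it at the start of Section 3. By Proposition \ref{simple}, $N$ is isometric to $(B,\bar g)$. In particular it has no inner boundary, so $N=\Omega$.

\subsection*{Proof of Corollary \ref{limits}}
The inner mass scales like a length. For (i), the Taylor expansions in \cite{W} show that the data of $\partial B_\tau$, rescaled to unit size, have
\[
\epsilon=O(\tau^2),\qquad E=\tfrac1{12}R(p)\tau^2+O(\tau^4),\qquad H=2-\tfrac13\tau^2\Ric(x,x)+O(\tau^3).
\]
By parity $D=O(\tau^3)$. If $R(p)>0$, apply Theorem \ref{cone}(ii) with $\theta=1/2$. If $R(p)=0$, the ball is itself a fill-in, so $\minn\ge0$, and \eqref{upper} gives the result.

For (ii), extend $k=g-\delta$ smoothly to $\R^3$. Then $\dot R[k]=R+O(\abs x^{-2-2\alpha})$ is integrable, and its integral is $16\pi m$. The rescaled data of $\{\abs x=r\}$ have $\epsilon=O(r^{-\alpha})$, so $r\epsilon^2\to0$. By \eqref{flat},
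\[
16\pi rE=\int_{\abs x<r}\dot R[k]+O(r\epsilon^2)\to16\pi m,\qquad16\pi rD=\int_{\abs x<r}\frac xr\,\dot R[k]+O(r\epsilon^2)\to0 .
\]
So Theorem \ref{cone}(ii) applies for large $r$ and gives the limit.

\subsection*{Proof of Corollary \ref{thr}}
If $\lambda=1+O(\epsilon)$, the data $(\gamma,\lambda H)$ have energy $E-(\lambda-1)+O(\epsilon^2)$ and dipole moment $D+O(\epsilon^2)$. Fix $\eta>0$, and apply Theorem \ref{cone} with $\theta$ small compared to $\eta$. For small $\epsilon$ there is a fill-in when $\lambda=1+E-\abs D-\eta\epsilon$, and there is none when $\lambda=1+E-\abs D+\eta\epsilon$. A fill-in for one value of $\lambda$ is also a fill-in for all smaller values, so the formula for $\lambda_0$ follows.

For antipodally invariant data, Proposition \ref{static} gives a static vacuum ball with Bartnik data $(\gamma,\lambda H)$. By Theorem \ref{rigid} it is the only fill-in of these data. Thus no fill-in exists for a larger value of $\lambda$, and $\lambda=\lambda_0$.

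\appendix

\section{Level sets and boundary terms}

Let $u$ be any smooth function, and put $W=\abs{\nabla u}$. Where $W>0$, Bochner's formula and the Gauss equation for the level sets give
\begin{equation}\label{bochner}
\dv\left(\nabla W-\Delta u\,\frac{\nabla u}W\right)=\frac{\abs{\nabla^2u}^2-(\Delta u)^2}{2W}+\frac W2(R-2\mathcal K),
\end{equation}
where $\mathcal K$ is the Gauss curvature of the level set.

On a boundary component $\Sigma$ with second fundamental form $A$, put $s=\abs{\nabla^\Sigma u}$ and $p=\partial_\nu u$. Where $s>0$, let $e=\nabla^\Sigma u/s$, and let $e'$ be a unit tangent to the level curve. The outward conormal of the level set is $(s\nu-pe)/W$. Therefore
\begin{align*}
Ws\kappa&=s^2A(e',e')-p\,\nabla^2_\Sigma u(e',e'),\\
W\partial_\nu W-p\Delta u&=s\big(e(p)-sA(e,e)\big)-p(\Delta_\Sigma u+H_gp).
\end{align*}
Since $\nabla^2_\Sigma u(e,e)=e(s)$, subtracting gives
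\begin{equation}\label{bdy}
\partial_\nu W-\frac{p\Delta u}W-s\kappa=-H_gW+\left\langle\nabla^\Sigma u,\nabla^\Sigma\arsinh\frac ps\right\rangle .
\end{equation}
Suppose that $u|_\Sigma$ has only nondegenerate critical points and that $W>0$ on $\Sigma$. Then $s\arsinh(p/s)\to0$ at the critical points, so we may integrate by parts. With the coarea formula we obtain
\begin{equation}\label{bdyint}
\int_\Sigma\left(\partial_\nu W-\frac{p\Delta u}W\right)-\int\!\!\int_{\Sigma\cap\{u=t\}}\kappa\,dt=-\int_\Sigma\left(\Delta_\Sigma u\,\arsinh\frac ps+H_gW\right).
\end{equation}

To derive \eqref{EH}, recall that for any local orthonormal frame $e_1,e_2,e_3$,
\[
R=-2\dv\Big(\sum_i(\dv e_i)e_i\Big)+\sum_i\left((\dv e_i)^2-\tr(\nabla e_i\circ\nabla e_i)\right).
\]
If $e_1=\nu$ on the boundary, then $\dv e_1=H_g$ there. So for $\zeta$ supported in the domain of the frame,
\[
\frac12\int\zeta R+\int_\Sigma\zeta H_g=\int\sum_i\left((\dv e_i)e_i(\zeta)+\frac\zeta2\left((\dv e_i)^2-\tr(\nabla e_i\circ\nabla e_i)\right)\right).
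\]
Fix a finite cover of $B$ by coordinate patches, with $\abs y$ as the first coordinate on those that meet $S^2$. On each patch apply the Gram--Schmidt process to the $g$-gradients of the coordinates. The resulting frames are smooth functions of $(y,\Gamma)$. Summing the last formula over a partition of unity on $B$ gives \eqref{EH}.

\section{The first moment of a linearized Hessian}

\begin{lemma}\label{first}
Write $z=x_3$. Let $\Theta$ be a symmetric trace-free matrix on $\R^3$ with $\int(1+\abs z)\abs\Theta^2<\infty$. Suppose that $\partial_i\partial_j\Theta_{ij}=0$, that the vector field $\Theta_{i3}$ is a gradient, and that on $\{z<0\}$ the matrix $\Theta$ is the Hessian of a harmonic function. Then $\int z\abs\Theta^2\ge0$.
\end{lemma}

\begin{proof}
Take the Fourier transform in $(x_1,x_2)$. Fix a nonzero frequency of length $n$, and rotate so that it points along $e_1$. Primes denote derivatives in $z$. For almost every frequency the following computation is valid.

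Since $\Theta_{i3}$ is a gradient, there is a function $f(z)$ with
\[
\hat\Theta_{13}=inf,\qquad\hat\Theta_{23}=0,\qquad\hat\Theta_{33}=f'.
\]
Put $F=f''-n^2f$. The double divergence and trace conditions give
\[
\hat\Theta_{11}=n^{-2}F'-f',\qquad\hat\Theta_{22}=-n^{-2}F'.
\]
In particular $f$ and its first three derivatives lie in $L^2((1+\abs z)dz)$, the second derivative by interpolation. We have
\[
\tfrac12|\hat\Theta|^2=|\hat\Theta_{12}|^2+\abs{f'}^2+n^2\abs f^2+n^{-4}\abs{F'}^2-n^{-2}\operatorname{Re}(F'\bar f').
\]
Both $\operatorname{Re}(F\bar f')$ and $\operatorname{Re}(f'\bar f)$ are total derivatives. Integrating by parts twice therefore gives
\[
-\int_\R z\operatorname{Re}(F'\bar f')=\int_\R z\operatorname{Re}(F\bar f'')=\int_\R z\abs F^2-n^2\int_\R z\left(\abs{f'}^2+n^2\abs f^2\right).
\]
Hence
\[
\frac12\int_\R z|\hat\Theta|^2=\int_\R z\left(|\hat\Theta_{12}|^2+n^{-4}\abs{F'}^2+n^{-2}\abs F^2\right).
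\]
On $\{z<0\}$ the columns of $\Theta$ are harmonic gradients, so $\hat\Theta_{12}=0$ and $F=0$ there. The right-hand side is thus nonnegative, and Plancherel's theorem completes the proof.
\end{proof}

\end{document}
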